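\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{block}[thm]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Coverings of degree 27 of the projective line and the integral
Hodge conjecture for abelian fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a very general polarized abelian fivefold of type $(1,1,1,1,d)$
satisfies the integral Hodge conjecture for one-cycles if and only if $d$ is
even. More generally, for the type $(d_1,\ldots,d_5)$ the conjecture holds if
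$d_5/d_4$ is even and fails if $d_5/d_3$ is odd. The positive answer comes from
coverings of $\PP^1$ of degree 27 and genus 34 with monodromy group $W(E_6)$,
whose Prym--Tyurin varieties we show to have 15 moduli. We also find all
effective curve classes on a very general fivefold of type $(1,1,1,1,2)$.
\end{abstract}

\section*{Introduction}

Let $(A,L)$ be a very general polarized abelian variety of dimension $g$ and
type $(d_1,\ldots,d_g)$, $d_i|d_{i+1}$. The Hodge classes in $H_2(A,\Z)$ are the
multiples of the minimal class
\[
\gamma_L=\frac{L^{g-1}}{(g-1)!\,d_1\cdots d_{g-1}},
\]
and the integral Hodge conjecture for one-cycles asks whether $\gamma_L$ is an
integral combination of classes of curves. For $g\leq 3$ this is so by a theorem
of Grabowski \cite{Gr}, see also \cite{To}. For principal polarizations in
dimension $g\geq 4$ the question goes back to Barton and Clemens \cite{BC}. It
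was answered in the negative by Engel, de Gaay Fortman and Schreieder
\cite{EGS1}, who proved that every curve has as its class an even multiple of
$\gamma_L$. The index of the subgroup of algebraic classes is 2 for $g=4,5$
\cite{EGS1} and 6 for $g=6$ \cite{EGS2}. Engel and Schreieder showed recently
that it is divisible by every prime $p\leq g/2$ \cite{ES}.

These papers deal with principal polarizations. In dimension $\leq 5$ the class
$2\gamma_L$ is algebraic for every type, thanks to Prym varieties, so only the
prime 2 matters. The failure of the conjecture passes by isogeny from principal
polarizations to those of odd degree, but polarizations of even degree may
behave differently. For instance the curves of genus 7 studied by Bardelli,
Ciliberto and Verra \cite{BCV} represent $\gamma_L$ on a general fourfold of type
$(1,1,1,2)$. They are double coverings branched in 4 points. In dimension five
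the analogous coverings have only 13 moduli out of the 15 required, and we have
not found in the literature a positive result for very general fivefolds of any
type.

In this paper we settle the problem for fivefolds of type $(1,1,1,1,d)$: the
conjecture holds if and only if $d$ is even. Thus it fails on a very general
principally polarized fivefold and holds on each of its 1023 connected \'etale
double covers. For an arbitrary type we prove that $\gamma_L$ is algebraic if
$d_5/d_4$ is even, and is not algebraic if $d_5/d_3$ is odd. The types with
$d_5/d_4$ odd and $d_4/d_3$ even are not decided here
(Question~\ref{open}).

The curves are found as follows. We consider coverings $\pi:X\to\PP^1$ of degree
27 with monodromy group $W(E_6)$, branched in 19 points. At 18 points the local
monodromy is a reflection. At the last one it is a product of four commuting
reflections. The Jacobian $J(X)$ has a quotient of dimension five, in which the
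class of $X$ has elementary divisors dividing 6. If all local monodromies were
reflections this class would be six times a principal one. The last branch point
makes one of the elementary divisors odd. We prove that the period mapping of
this 16-dimensional family is dominant, and deduce that $3\gamma_L$ is effective
whenever $d_5/d_4$ is even. Then $\gamma_L=3\gamma_L-2\gamma_L$ is algebraic.

The Prym--Tyurin varieties of $W(E_6)$-coverings were introduced by Kanev
\cite{Ka1}. Lange and Rojas \cite{LR} considered further local monodromies for
which the polarization remains a multiple of a principal one. The method of
proving dominance by means of the monodromy quadratic forms of a totally
degenerate covering is that of Alexeev, Donagi, Farkas, Izadi and Ortega
\cite{ADFIO}, who treated 24 reflections and $\mathcal{A}_6$. For the negative
result we use the harmonic volume of B.~Harris \cite{Ha} and Nori's theorem on
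the Abel--Jacobi mapping of a very general abelian variety \cite{No}. The case
where $d_5/d_2$ is odd also follows from \cite{EGS1} by specialization to a
product. Our argument does not depend on that paper.

The paper is arranged as follows. In Section~\ref{s1} we view curve classes as
polarizations and compare different types by isogenies. In Section~\ref{s2} we
describe the homology of the Prym--Tyurin variety by explicit cycles and
calculate their intersection numbers modulo 2 (Lemma~\ref{parity}).
Section~\ref{s3} gives a criterion for the dominance of the period mapping
(Proposition~\ref{criterion}) and verifies it for our coverings.
Section~\ref{s4} contains the obstruction. The main results are
Theorem~\ref{all} and Theorem~\ref{main} in Section~\ref{s5}. There we also
determine the algebraic classes of all codimensions for the type $(1,1,1,1,d)$
(Corollary~\ref{image}), and we show that for $d=2$ a positive multiple
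$k\gamma_L$ is effective exactly when $k\geq 2$ (Theorem~\ref{effective}).
Appendix~A contains an elementary estimate used in Section~\ref{s4}.

\medskip
\noindent{\bf Notation and conventions.}
We work over $\mathbb{C}$. Very general means outside a countable union of
proper closed subvarieties of the moduli space. An integral class is algebraic,
resp.\ effective, if it is a combination of classes of subvarieties with
integer, resp.\ nonnegative integer, coefficients. A polarization and its class
in $H^2$ are denoted by the same letter. We write $T^k=(\R/\Z)^k$.

\medskip
\noindent{\bf Contents.}
1.~Curve classes and polarization types,\;
2.~Prym--Tyurin varieties of coverings of degree 27,\;
3.~The period mapping near a degenerate covering,\;
4.~Volumes bounded by curves,\;
5.~Algebraicity results,\;
Appendix~A.~An isoperimetric inequality on the torus.

\section{Curve classes and polarization types}\label{s1}

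\begin{block}\label{forms}
Let $A$ be an abelian variety of dimension $g$ and let $H=H^1(A,\Z)$. We identify
$H^{2g-2}(A,\Z)=H_2(A,\Z)$ with the group of alternating forms
$H\times H\to\Z$. If $f:C\to A$ is a morphism from a smooth projective curve,
then
\[
f_*[C](\alpha,\beta)=\int_C f^*\alpha\wedge f^*\beta .
\]
A form $\gamma$ is a Hodge class if $H^{1,0}$ is isotropic for it. We call it
\emph{positive} if moreover $\sqrt{-1}\,\gamma(\omega,\overline\omega)>0$ for
all nonzero $\omega\in H^{1,0}$, that is, if it polarizes the Hodge structure
$H$. The \emph{type} of a positive class is its sequence of elementary divisors
$(\delta_1,\ldots,\delta_g)$, $\delta_i|\delta_{i+1}$. For any $\gamma$ we denote
by $2m(\gamma)$ the rank of its reduction modulo 2. For a positive class
$m(\gamma)$ is the number of odd $\delta_i$.

If $L$ has type $(d_1,\ldots,d_g)$, the elementary divisors of $L^{g-1}/(g-1)!$
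are the products $\prod_{j\neq i}d_j$. So $\gamma_L$ is a positive class of type
\begin{equation}\label{dualtype}
(1,\;d_g/d_{g-1},\;d_g/d_{g-2},\;\ldots,\;d_g/d_1).
\end{equation}
It is the dual polarization of $L$. We refer to \cite[\S3]{Ka2} for dual
polarizations and for period mappings of arbitrary type. If $(A,L)$ is very
general, its rational Hodge classes are the polynomials in $L$
\cite[Ch.~17]{BL}. Hence every irreducible curve on it has class $k\gamma_L$ for
some integer $k>0$.
\end{block}

\begin{block}\label{families}
Fix a lattice $H$ of rank $2g$ with a nondegenerate alternating form $\gamma$.
The Hodge structures of weight one on $H$ polarized by $\gamma$ form a Siegel
space $\mathfrak{H}=\mathfrak{H}(H,\gamma)$. A point $\tau\in\mathfrak{H}$ turns
the real torus $\mathrm{Hom}(H,\R/\Z)$ into an abelian variety $A_\tau$ with the
positive class $\gamma$. Dividing by a torsion free congruence subgroup of
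$Sp(H,\gamma)$ one obtains a projective abelian scheme
$\mathcal{A}\to\mathcal{M}$ over a smooth irreducible variety. The following two
facts are standard. They hold because the relative Chow variety has countably
many components, finitely many in each degree, all proper over $\mathcal{M}$.
\begin{itemize}
\item[(a)] The locus in $\mathcal{M}$ where $\gamma$ is effective is Zariski
closed. A monodromy invariant class which is algebraic on a very general fiber
is algebraic on every fiber.
\item[(b)] Suppose $k\gamma$ is the class of an irreducible curve on a very
general fiber. Then there are a connected finite \'etale covering $S$ of a
nonempty Zariski open subset of $\mathcal{M}$, a smooth projective family of
curves $\mathcal{C}\to S$, and an $S$-morphism
$f:\mathcal{C}\to\mathcal{A}_S$ with $f_{s*}[C_s]=k\gamma$ for every $s\in S$.
\end{itemize}
We call a type \emph{effective} if every positive class of this type, on every
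abelian variety, is effective. By (a) it is enough to check this for the
$A_\tau$ with $\tau$ in some nonempty open subset of $\mathfrak{H}$.
\end{block}

\begin{lem}\label{isogeny}
If the type $(\delta_1,\ldots,\delta_g)$ is effective, so is every type
$(\delta'_1,\ldots,\delta'_g)$ with $\delta_i|\delta'_i$ for all $i$.
\end{lem}
\begin{proof}
Let $\gamma'$ be a positive class of the second type on $A'$. Choose a symplectic
basis $\{a_i,b_i\}$ of $H'=H^1(A',\Z)$ with $\gamma'(a_i,b_i)=\delta'_i$. The
vectors $a_i$ and $(\delta_i/\delta'_i)b_i$ span a lattice $H\supset H'$, on
which $\gamma'$ extends to a polarization $\gamma$ of the first type. The
inclusion of Hodge structures $H'\subset H$ is induced by an isogeny
$\varphi:A\to A'$, and $\varphi_*\gamma=\gamma'$.
\end{proof}

\begin{lem}\label{prym}
The type $(2,2,2,2,2)$ is effective.
\end{lem}
\begin{proof}
A general principally polarized fivefold is the Prym variety of an \'etale
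double covering by Wirtinger's theorem (see \cite{Be}). The Abel--Prym curve has
twice the minimal class \cite[Ch.~12]{BL}.
\end{proof}

\section{Prym--Tyurin varieties of coverings of degree 27}\label{s2}

\begin{block}\label{e6}
Let $R$ be the root lattice of type $E_6$, with $(r,r)=2$ for the roots. Let
$V=R\otimes\Q$, let $W$ be the Weyl group, and let $\Omega\subset V$ be the orbit
of a minuscule weight. It has 27 elements. For $\lambda,\mu\in\Omega$ one has
$(R,\lambda)\subset\Z$ and $(\lambda,\mu)\in\{\frac43,\frac13,-\frac23\}$. A root
has product $\pm1$ with twelve elements of $\Omega$ and is orthogonal to the
others. Since $V$ has a unique invariant quadratic form up to a factor,
\begin{equation}\label{six}
\sum_{\lambda\in\Omega}(x,\lambda)(y,\lambda)=6(x,y)
\qquad\text{for all } x,y\in V.
\end{equation}
We embed $V$ in $\Q^\Omega$ by $x\mapsto((x,\lambda))_\lambda$. By \eqref{six}
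the matrix $\frac16((\lambda,\mu))_{\lambda,\mu}$ is the orthogonal projection
of $\Q^\Omega$ onto $V$.
\end{block}

\begin{block}\label{cover}
Let $w_1,\ldots,w_n$ be involutions which generate $W$ and satisfy
$w_1\cdots w_n=1$. Let $V_k\subset V$ be the $(-1)$-eigenspace of $w_k$. Choose
distinct points $o,p_1,\ldots,p_n\in\PP^1$ and simple arcs $\ell_k$ from $o$ to
$p_k$, which meet only at $o$ and leave it in cyclic order. Assigning $w_k$ to
the loop around $p_k$ determined by $\ell_k$ we obtain a smooth connected curve
$X$ and a covering $\pi:X\to\PP^1$ with $\pi^{-1}(o)=\Omega$. We denote by
$\ell_{k,\lambda}$ the lifting of $\ell_k$ which starts at $\lambda$.

The components of $X\times_{\PP^1}X$ correspond to the orbits of $W$ on
$\Omega\times\Omega$. So every $W$-invariant matrix indexed by $\Omega$ defines a
correspondence on $X$, and hence an endomorphism of the Hodge structure
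$H_1(X,\Q)$. Products of matrices give compositions, symmetric matrices give
endomorphisms self-adjoint for the intersection form, and integral matrices
preserve $H_1(X,\Z)$. A constant matrix acts as zero because $H_1(\PP^1)=0$.
Let $\kappa$ be the endomorphism given by $((\lambda,\mu))$. This is Kanev's
correspondence \cite{Ka1} up to normalization. It is also given by the integral
matrix $((\lambda,\mu)-\frac13)$. Therefore $\kappa$ preserves $H_1(X,\Z)$, and
$\frac16\kappa$ is the orthogonal projection onto $\Lambda_\Q$, where
\[
\Lambda=\{z\in H_1(X,\Z)\;|\;\kappa z=6z\}.
\]
The Prym--Tyurin variety is the abelian subvariety of $J(X)$ with homology
$\Lambda$. We need its dual. By Poincar\'e duality $\Lambda$ is a primitive Hodge
substructure of $H^1(X,\Z)$, so there is a quotient $J(X)\to A_X$ with
$H^1(A_X,\Z)=\Lambda$. By (\ref{forms}) the image of $[X]$ under
$X\to J(X)\to A_X$ is the restriction of the intersection form to $\Lambda$. We
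denote this positive and effective class by $\gamma_X$.
\end{block}

\begin{lem}\label{exponent}
The elementary divisors of $\gamma_X$ divide 6.
\end{lem}
\begin{proof}
The lattice $H_1(X,\Z)$ is unimodular and $\Lambda$ is primitive in it. So the
dual lattice $\Lambda^\vee\subset\Lambda_\Q$ is the orthogonal projection of
$H_1(X,\Z)$. Hence $6\Lambda^\vee=\kappa H_1(X,\Z)\subset\Lambda$.
\end{proof}

\noindent
Let $Z=\{v=(v_1,\ldots,v_n)\in\bigoplus_kV_k\;|\;\sum_kv_k=0\}$. For $v\in Z$
consider the chain
\[
z(v)=\sum_{k=1}^n\sum_{\lambda\in\Omega}(v_k,\lambda)\,\ell_{k,\lambda}.
\]

\begin{lem}\label{rank}
The chains $z(v)$ are cycles, and their classes fill $\Lambda_\Q$. One has
$2\dim A_X=\sum_k\dim V_k-12$.
\end{lem}
\begin{proof}
The points $o,p_k$, the arcs $\ell_k$ and their complement form a cell
decomposition of $\PP^1$. Its lifting to $X$ has the chain complex
\[
\Q^\Omega\longrightarrow(\Q^\Omega)^n\longrightarrow
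\Q^\Omega\oplus\bigoplus_k\Q^\Omega/(w_k-1)\Q^\Omega .
\]
The endomorphism $\frac16\kappa$ is induced by the projection
$\Q^\Omega\to V$ in each term. So $\Lambda_\Q$ is the middle homology of
\[
V\longrightarrow V^n\longrightarrow V\oplus\bigoplus_kV/V_k .
\]
The second arrow sends $(v_k)$ to $(-\sum v_k,(v_k\bmod V_k))$, and its kernel is
$Z$. Since $V^W=0$, the first arrow is injective and $\sum_kV_k=V$. Thus
$\dim Z=\sum\dim V_k-6$ and $\dim\Lambda_\Q=\dim Z-6$.
\end{proof}

\begin{lem}\label{parity}
Let $v,v'\in Z\cap R^n$. Then $z(v),z(v')\in\Lambda$ and
\[
z(v)\cdot z(v')\equiv\sum_{k=1}^n(v_k,v'_k)\pmod 2 .
\]
\end{lem}
\begin{proof}
The coefficients of both cycles are integers. We calculate $z(v')$ with slightly
perturbed arcs $\ell'_k$, which join a nearby point $o'$ to the $p_k$. We choose
them in general position with respect to the $\ell_j$, so that in particular
$\ell_k$ and $\ell'_k$ have different tangent directions at $p_k$.

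Over an interior crossing of $\ell_j$ and $\ell'_k$ the two labellings of the
fiber differ by some $w\in W$. By \eqref{six} this fiber contributes
\[
\pm\sum_\lambda(v_j,\lambda)(v'_k,w\lambda)=\pm6(wv_j,v'_k),
\]
which is even.

Consider the fiber over $p_k$. If $w_k\lambda=\lambda$, then $(v_k,\lambda)=0$.
An orbit $\{\lambda,w_k\lambda\}$ of length two is a simple ramification point.
The cycle $z(v)$ passes through it along the path
$\ell_{k,\lambda}-\ell_{k,w_k\lambda}$ with multiplicity $(v_k,\lambda)$, and
similarly for $z(v')$. The two paths cross transversally, so this point
contributes $\pm(v_k,\lambda)(v'_k,\lambda)$. Modulo 2 the fiber over $p_k$
therefore contributes
$\frac12\sum_\lambda(v_k,\lambda)(v'_k,\lambda)=3(v_k,v'_k)$.
\end{proof}

\noindent
If $w_k$ is a reflection, then $R\cap V_k$ is generated by a root and the $k$-th
term in Lemma~\ref{parity} is even. To obtain an odd intersection number we need
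a branch point of another kind.

\section{The period mapping near a degenerate covering}\label{s3}

\begin{block}\label{period}
We keep the topological covering of (\ref{cover}) fixed and vary the complex
structure of $(\PP^1,p_1,\ldots,p_n)$ in the Teichm\"uller space $\mathcal{T}$,
the universal cover of $\mathcal{M}_{0,n}$. The lattice $\Lambda$ and the form
$\gamma_X$ do not change, and we obtain a holomorphic period mapping
\[
\varPhi:\mathcal{T}\longrightarrow\mathfrak{H}(\Lambda,\gamma_X).
\]
By an \emph{interval} we mean a set $I=[i,j]$ of consecutive integers in
$\{1,\ldots,n-1\}$ with $2\leq\#I\leq n-2$. A family of intervals is
\emph{nested} if any two members are disjoint or one contains the other. Let
$h_I=w_iw_{i+1}\cdots w_j$. For $v\in Z$ let $v_I=\sum_{k\in I}v_k$, and let
$\overline{v}_I$ be the orthogonal projection of $v_I$ to the subspace of $V$
fixed by $h_I$. We define a quadratic form on $Z$ by
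\[
Q_I(v)=(\overline{v}_I,\overline{v}_I).
\]
The next statement adapts the dominance criterion of \cite{ADFIO} to arbitrary
involutions.
\end{block}

\begin{pro}\label{criterion}
Let $g=\dim A_X$. Suppose that for some nested family the forms $Q_I$ span a
space of dimension at least $g(g+1)/2$. Then the image of $\varPhi$ contains a
nonempty open set.
\end{pro}
\begin{proof}
Enlarging the family we may assume it is maximal. It has then $n-3$ members.

\emph{Step 1.} We calculate the monodromy. Choose disjoint simple closed curves
$c_I$, where $c_I$ separates the $p_k$ with $k\in I$ from $o$ and from the other
branch points. We arrange that $c_I$ crosses once each $\ell_k$ with $k\in I$,
that it misses the other arcs, and that all the crossings lie on one subarc of
$c_I$ contained in a small disk about $o$. The liftings of this subarc are
labelled by $\Omega$. The components $C_O$ of $\pi^{-1}(c_I)$ correspond to the
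orbits $O$ of $h_I$ on $\Omega$, and $C_O$ has degree $\#O$ over $c_I$. For any
$\lambda\in O$,
\begin{equation}\label{crossing}
z(v)\cdot C_O=\pm\sum_{\mu\in O}(v_I,\mu)
=\pm\,\#O\cdot(\overline{v}_I,\lambda).
\end{equation}
Let $\nu$ be a common multiple of the orders of the $h_I$. The $\nu$-th power of
the Dehn twist along $c_I$ lifts to the product of the $(\nu/\#O)$-th powers of
the twists along the $C_O$. This lifting is compatible with $\kappa$. It acts on
$\Lambda$ as $1+N_I$, where
\[
N_Iz=\pm\sum_O\frac{\nu}{\#O}\,(z\cdot C_O)\,C_O .
\]
From \eqref{crossing} and \eqref{six} we obtain
\begin{equation}\label{monodromy}
z(v)\cdot N_Iz(v)=\pm\,\nu\sum_{\lambda\in\Omega}(\overline{v}_I,\lambda)^2
=\pm\,6\nu\,Q_I(v).
\end{equation}

\emph{Step 2.} The curves $C_O$, for all $I$ and $O$, are pairwise disjoint. So
the images of all $N_I$ lie in one Lagrangian subspace
$\Lambda_0\subset\Lambda_\Q$. The symmetric forms $B_I(z,z')=z\cdot N_Iz'$ vanish
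if one argument is in $\Lambda_0$. Hence $N_I\Lambda_0=0$, and the $B_I$ are forms
on the $g$-dimensional space $\Lambda_\Q/\Lambda_0$. By \eqref{monodromy} and the
hypothesis they span the space of all symmetric forms on it.

Choose a symplectic basis of $\Lambda_\Q$ which extends a basis of $\Lambda_0$.
Then $\varPhi$ is given by a symmetric $g\times g$ matrix $\tau$ with
$\mathrm{Im}\,\tau>0$, on which $1+N_I$ acts by $\tau\mapsto\tau\pm B_I$.

\emph{Step 3.} Pinching the $c_I$ gives a point of
$\overline{\mathcal{M}}_{0,n}$. It has local coordinates $q_I$ such that
$\mathcal{M}_{0,n}$ is given by $\prod q_I\neq0$ and a loop around $q_I=0$
induces the Dehn twist along $c_I$. Put $q_I=\zeta_I^\nu$. On a punctured
polydisk with coordinates $\zeta_I$ the matrix $\tau$ is a multivalued
holomorphic function, which increases by $\pm B_I$ along a loop around
$\zeta_I=0$.

Let $M$ be a positive integer such that the matrices $MB_I$ are integral, and let
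$x\in\Z^g$. The function $\exp(2\pi\sqrt{-1}\,M\,{}^tx\tau x)$ is single valued,
nowhere zero and bounded by 1. It extends holomorphically to the polydisk, with
zeros only on the coordinate hyperplanes. It is therefore a monomial in the
$\zeta_I$ times a unit. Taking logarithmic derivatives and varying $x$ we find
\[
\lim_{\zeta\to0}\;2\pi\sqrt{-1}\;\zeta_I\frac{\partial\tau}{\partial\zeta_I}
=\pm B_I .
\]
By Step 2 the differential $d\varPhi$ is surjective for $\zeta$ near 0.
\end{proof}

\begin{block}\label{data}
We now choose the monodromy. Write $V=U\oplus U^\perp$, where $U=\Q^4$ has the
orthonormal basis $e_1,\ldots,e_4$ and the plane $U^\perp$ is spanned by unit
vectors $t_1,t_2,t_3$ with $t_1+t_2+t_3=0$. Thus $(t_i,t_j)=-\frac12$ for
$i\neq j$. The 72 roots are
\[
\pm e_i\pm e_j,\qquad \pm e_i\pm t_1,\qquad
\tfrac12(\pm1,\pm1,\pm1,\pm1)\pm t_l ,
\]
where $l=2$ if the number of minus signs in the parenthesis is even and $l=3$ if
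it is odd. We write $s_r$ for the reflection in $r$. Let
\[
\rho_1=e_1+e_2,\quad\rho_2=e_1-e_2,\quad\rho_3=e_3+e_4,\quad\rho_4=e_3-e_4 .
\]
The involution $\varepsilon=s_{\rho_1}s_{\rho_2}s_{\rho_3}s_{\rho_4}$ is $-1$ on
$U$ and $1$ on $U^\perp$. Consider also the roots
\begin{align*}
r_1&=(0,1,0,0)+t_1, & r_2&=\tfrac12(1,-1,1,-1)+t_2,\\
r_3&=\tfrac12(1,1,-1,-1)+t_2, & r_4&=\tfrac12(-1,1,1,1)+t_3,\\
r_5&=\tfrac12(-1,1,-1,-1)+t_3, & r_6&=(1,0,0,0)+t_1,
\end{align*}
and $r_7=e_1+e_3$. We will use the relations
\begin{gather}
r_6-r_1=e_1-e_2,\qquad r_3-r_2=e_2-e_3,\label{differences}\\
(r_1,r_2)=(r_3,r_4)=(r_5,r_6)=-1,\qquad (r_7,\rho_j)=1\quad(1\leq j\leq4).
\label{products}
\end{gather}
Let $n=19$ and
\begin{equation}\label{tuple}
(w_1,\ldots,w_{19})=(s_{r_1},s_{r_1},s_{r_2},s_{r_2},\ldots,s_{r_7},s_{r_7},\;
s_{\rho_1},s_{\rho_2},s_{\rho_3},s_{\rho_4},\;\varepsilon).
\end{equation}
The product is 1. The group generated by the $w_k$ contains the reflections in
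$e_1-e_2$, in $e_3\pm e_4$ and in $s_{r_2}(r_3)=e_2-e_3$, so it contains
$W(D_4)$. Every root outside $U$ is conjugate under $W(D_4)$ to $\pm r_1$,
$\pm r_2$ or $\pm r_4$. So the $w_k$ generate $W$.

A reflection acts on $\Omega$ as a product of 6 transpositions, and $\varepsilon$
as a product of 12. Hence $2g(X)-2=-54+18\cdot6+12$ and $g(X)=34$. By
Lemma~\ref{rank} one has $\dim A_X=\frac12(18+4-12)=5$.
\end{block}

\begin{lem}\label{odd}
For the monodromy \eqref{tuple} the form $\gamma_X$ takes an odd value.
\end{lem}
\begin{proof}
Define $v$ and $v'$ by
\[
v_1=r_1,\quad v_{11}=-r_6,\quad v_{19}=e_1-e_2,\qquad
v'_3=r_2,\quad v'_5=-r_3,\quad v'_{19}=e_2-e_3,
\]
the other components being zero. They belong to $Z\cap R^{19}$ by
\eqref{differences}. Lemma~\ref{parity} gives
$z(v)\cdot z(v')\equiv(e_1-e_2,e_2-e_3)\equiv1\pmod2$.
\end{proof}

\begin{lem}\label{span}
For the monodromy \eqref{tuple} the 15 forms $Q_I$ of the nested family
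\begin{gather*}
[2i-1,2i]\quad(1\leq i\leq7),\qquad[1,4],\quad[5,8],\quad[9,12],\quad[1,12],\\
[1,14],\quad[1,15],\quad[1,16],\quad[1,17]
\end{gather*}
are linearly independent.
\end{lem}
\begin{proof}
Take independent variables $y_0,y_1,y_2,y_3,x_7$ and put
\[
(x_1,\ldots,x_6)=(y_0-y_1,\;y_0+y_2,\;y_0-y_2,\;y_0+y_3,\;y_0-y_3,\;y_0+y_1).
\]
The component of $u=\sum_{i=1}^6x_ir_i$ in $U^\perp$ is
$2y_0(t_1+t_2+t_3)=0$, and
\[
u=(y_0+y_1,\;2y_0-y_1-y_2,\;y_2+y_3,\;y_3-y_0)\in U.
\]
The linear mapping $(y_0,\ldots,y_3)\mapsto u$ is bijective. Define $v\in Z$ by
$v_{2i-1}=x_ir_i$ for $1\leq i\leq7$ and $v_{19}=-u-x_7r_7$, the other components
being zero. Let $\mathcal{Q}$ be the span of the fifteen expressions $Q_I(v)$.
It suffices to show that $\mathcal{Q}$ is the whole 15-dimensional space of
quadratic forms in our five variables.

For the first eleven intervals one has $h_I=1$. The intervals $[2i-1,2i]$ give
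$x_i^2\in\mathcal{Q}$ for $1\leq i\leq 7$. By \eqref{products} the next three give
$x_1x_2,\,x_3x_4,\,x_5x_6\in\mathcal{Q}$. So modulo $\mathcal{Q}$ one has
\[
y_0y_i\equiv0,\qquad y_i^2\equiv-y_0^2,\qquad y_iy_j\equiv y_0^2
\qquad(1\leq i,j\leq3,\;i\neq j).
\]
The interval $[1,12]$ gives
\[
0\equiv(u,u)=6y_0^2+2(y_1^2+y_2^2+y_3^2)+2y_1y_2+2y_2y_3-2y_0(y_1+2y_2+y_3)
\equiv4y_0^2 .
\]
Hence $\mathcal{Q}$ contains all quadratic forms in $y_0,\ldots,y_3$.

For $I=[1,14+j]$, $0\leq j\leq3$, one has $h_I=s_{\rho_1}\cdots s_{\rho_j}$ and
$v_I=u+x_7r_7\in U$. By \eqref{products},
\[
Q_I(v)=\tfrac12\sum_{i=j+1}^4\bigl((u,\rho_i)+x_7\bigr)^2 .
\]
So each of the four squares is in $\mathcal{Q}$, and therefore so is each product
$x_7(u,\rho_i)$. The $(u,\rho_i)$ form a basis of the linear forms in
$y_0,\ldots,y_3$, which completes the proof.
\end{proof}

\begin{pro}\label{three}
The type $(3,6,6,6,6)$ is effective.
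\end{pro}
\begin{proof}
Consider the coverings with monodromy \eqref{tuple}, and let
$(\delta_1,\ldots,\delta_5)$ be the type of $\gamma_X$. By
Proposition~\ref{criterion} and Lemma~\ref{span} the varieties $A_X$ cover a
nonempty open subset of the Siegel space. The class $\gamma_X$ is effective on
each of them, so its type is effective by (\ref{families}).
Lemma~\ref{exponent} gives $\delta_i|6$, and Lemma~\ref{odd} then gives
$\delta_1|3$. We conclude by Lemma~\ref{isogeny}.
\end{proof}

\section{Volumes bounded by curves}\label{s4}

\begin{block}\label{volume}
In this section chains are smooth singular chains with integer coefficients,
regarded as currents. If $c=\partial B$ is a 2-cycle in $T^3$, let
\[
\vol(c)=\int_Bdx_1\wedge dx_2\wedge dx_3\;\in\;\R/\Z .
\]
This does not depend on $B$, is additive in $c$, and changes sign when $c$ is
replaced by $(-1)_*c$.

Let $A$ be an abelian variety and let $\gamma\in H_2(A,\Z)$. We view the elements
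of $H^1(A,\Z)$ as homomorphisms $A\to\R/\Z$. A triple
$F=(\alpha_1,\alpha_2,\alpha_3):A\to T^3$ is \emph{isotropic} if
$\gamma(\alpha_i,\alpha_j)=0$ for all $i,j$. In this case $F_*c$ bounds for every
2-cycle $c$ whose class is a multiple of $\gamma$, so $\vol(F_*c)$ is defined.
For a curve in its Jacobian this is the harmonic volume of Harris \cite{Ha}.
\end{block}

\begin{lem}\label{seven}
Let $c$ be a 2-cycle on $A$ whose class $\gamma$ is positive and satisfies
$m(\gamma)\geq3$. Then $\vol(F_*c)\neq0$ for some isotropic triple $F$.
\end{lem}
\begin{proof}
The elementary divisors $\delta_1,\delta_2,\delta_3$ of $\gamma$ are odd. Take the
corresponding pairs $a_i,b_i$ of a symplectic basis and replace $a_i$ by
$(\delta_3/\delta_i)a_i$. These six classes define a homomorphism $A\to T^6$,
with coordinates $x_i=a_i$, $y_i=b_i$. The image $c'$ of $c$ is homologous to
$\delta_3c_0$, where $c_0=T_1+T_2+T_3$ and $T_i$ is the coordinate torus with
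coordinates $(x_i,y_i)$.

Consider the following seven homomorphisms $T^6\to T^3$, where $(i,j,l)$ runs
through the cyclic permutations of $(1,2,3)$:
\begin{gather*}
F_0=(x_1+x_2+x_3,\;y_1-y_2,\;y_1-y_3),\\
F'_l=(x_i+x_j,\;y_i-y_j,\;y_l),\qquad F''_l=(x_l,\;y_i,\;y_j).
\end{gather*}
Composed with $A\to T^6$ each of them is an isotropic triple. Put
$\beta_l=dy_i\wedge dy_j$. The pull-backs of the volume form are respectively
\[
(dx_1+dx_2+dx_3)\wedge(\beta_1+\beta_2+\beta_3),\quad
-(dx_i+dx_j)\wedge(\beta_i+\beta_j),\quad dx_l\wedge\beta_l .
\]
The sum of these seven forms is zero. Integrating it over a chain with boundary
$c'-\delta_3c_0$ we obtain
\[
\sum_F\vol(F_*c')=\delta_3\sum_F\vol(F_*c_0).
\]
The mapping $F''_l$ sends each of the three tori to a circle. The mapping $F'_l$
sends $T_l$ to a circle, and it sends $T_i$ and $T_j$ isomorphically to the same
torus with opposite orientations. So these six terms on the right vanish. The
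cycle $F_{0*}c_0$ is the product of a circle with the sum of the three closed
geodesics of $T^2$ through 0 in the directions $(1,1)$, $(-1,0)$, $(0,-1)$. This
sum bounds the triangle with vertices $(0,0)$, $(1,1)$, $(0,1)$, so
$\vol(F_{0*}c_0)=\frac12$. Since $\delta_3$ is odd,
$\sum_F\vol(F_*c')=\frac12\neq0$.
\end{proof}

\begin{block}\label{nori}
We need the following theorem of Nori \cite{No}, for which see also
\cite[Introduction and \S2]{KK}. \emph{Let $(A,L)$ be a very general polarized
abelian variety of dimension $g\geq4$. Then the Abel--Jacobi image of every
homologically trivial algebraic one-cycle is torsion in the intermediate Jacobian
of $H^{2g-3}(A)/L^{g-2}H^1(A)$.} The statement is invariant under isogeny, so the
type of $L$ plays no role. The quotient is dual to the primitive part of
$H^3(A)$. Thus the theorem says: if $\partial\Gamma$ is an algebraic one-cycle
and $\xi$ is a translation invariant 3-form whose class is rational and
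primitive, then $\int_\Gamma\xi\in\Q$.

If $(\alpha_1,\alpha_2,\alpha_3)$ is isotropic for $\gamma_L$, then
$\alpha_1\wedge\alpha_2\wedge\alpha_3$ is primitive. Indeed, we may assume the
$\alpha_i$ independent. They are then the vectors $a_1,a_2,a_3$ of a rational
basis in which $L$ is proportional to $\sum a_i\wedge b_i$, and
$L^{g-2}\wedge a_1\wedge a_2\wedge a_3=0$.
\end{block}

\begin{pro}\label{vanishing}
Let $g\geq4$ and let $f:\mathcal{C}\to\mathcal{A}_S$ be a family of curves of
class $k\gamma$ as in (\ref{families})(b). Then $\vol(F_*f_{s*}C_s)=0$ for every
$s\in S$ and every isotropic triple $F$.
\end{pro}
\begin{proof}
Let $\tilde S$ be any connected component of
$S\times_{\mathcal{M}}\mathfrak{H}$. It is a finite unramified covering of the
complement of a proper analytic subset of $\mathfrak{H}$, so its image in
$\mathfrak{H}$ is dense. Over $\tilde S$ all fibers of $\mathcal{A}$ are
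identified with one real torus. Fix an isotropic triple
$F=(\alpha_1,\alpha_2,\alpha_3)$ in $H$ and consider the continuous function
\[
\psi:\tilde S\to\R/\Z,\qquad\psi(s)=\vol(F_*f_{s*}C_s).
\]

\emph{Step 1.} We claim $\psi$ is constant. The cycle
$f_{s*}C_s-(-1)_*f_{s*}C_s$ is homologically trivial. If $\Gamma$ bounds it, then
$2\psi(s)\equiv\int_\Gamma\alpha_1\wedge\alpha_2\wedge\alpha_3$. By (\ref{nori})
$\psi$ takes values in $\Q/\Z$ outside a countable union of proper analytic
subsets of $\tilde S$. The complement of such a union is dense and path
connected, which proves the claim.

\emph{Step 2.} We claim $\psi$ takes values arbitrarily close to 0. For a real
class $\alpha=\omega+\overline\omega$ with $\omega\in H^{1,0}(A_\tau)$ let
$\|\alpha\|_\tau^2=2\sqrt{-1}\,\gamma(\omega,\overline\omega)$. Represent
$\alpha$ by a translation invariant form. If $s$ lies over $\tau$, the square of
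the $L^2$-norm of $f_s^*\alpha$ on $C_s$ equals $k\|\alpha\|^2_\tau$, because
$f_s$ is holomorphic and has class $k\gamma$. Lemma~\ref{isoperimetric} and the
Cauchy--Schwarz inequality give
\begin{equation}\label{estimate}
\dist(\psi(s),0)\leq\sum_{i<j}\int_{C_s}|f_s^*\alpha_i\wedge f_s^*\alpha_j|
\leq k\sum_{i<j}\|\alpha_i\|_\tau\|\alpha_j\|_\tau .
\end{equation}
Since $F$ is isotropic, there is a symplectic basis $\{a_i,b_i\}$ of $H_\R$ with
$\gamma(a_i,b_i)=1$ such that the $\alpha_j$ lie in the span of
$a_1,\ldots,a_g$. For $\epsilon>0$ the vectors $a_i+\sqrt{-1}\,\epsilon b_i$ span
the subspace $H^{1,0}$ of a point $\tau\in\mathfrak{H}$, and there
$\|a_i\|^2_\tau=\epsilon$. So the right-hand side of \eqref{estimate} is a
continuous function on $\mathfrak{H}$ with infimum 0. The image of $\tilde S$ is
dense, and the claim follows.

The two steps show that $\psi=0$.
\end{proof}

\begin{cor}\label{even}
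Let $(A,L)$ be very general of type $(d_1,\ldots,d_g)$, where $g\geq4$ and
$d_g/d_{g-2}$ is odd. Then the class of every curve on $A$ is an even multiple of
$\gamma_L$.
\end{cor}
\begin{proof}
Otherwise some irreducible curve has class $k\gamma_L$ with $k$ odd, and there is
a family as in (\ref{families})(b). By \eqref{dualtype} one has
$m(k\gamma_L)\geq3$. For any member of the family Lemma~\ref{seven} contradicts
Proposition~\ref{vanishing}.
\end{proof}

\section{Algebraicity results}\label{s5}

The first theorem needs no generality assumption.

\begin{thm}\label{all}
Let $A$ be an abelian fivefold and let $\gamma\in H_2(A,\Z)$ be a Hodge class
whose reduction modulo 2 has rank at most 2. Then $\gamma$ is algebraic. If
$\gamma$ is positive, then $k\gamma$ is effective for every $k\geq2$.
\end{thm}
\begin{proof}
Suppose first that $\gamma$ is positive of type $(\delta_1,\ldots,\delta_5)$. By
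hypothesis $\delta_2,\ldots,\delta_5$ are even. So $3\gamma$ is effective by
Proposition~\ref{three} and Lemma~\ref{isogeny}. The class $2\gamma$ is effective
by Lemma~\ref{prym} and Lemma~\ref{isogeny}. Every $k\geq2$ is a sum of twos and
threes, and $\gamma=3\gamma-2\gamma$.

In general choose an ample class $L$. For $N\gg0$ the class $\gamma+2NL^4$ is
positive, and it has the same reduction modulo 2 as $\gamma$. It is therefore
algebraic, and so is $\gamma$.
\end{proof}

\begin{thm}\label{main}
Let $(A,L)$ be a very general polarized abelian fivefold of type
$(d_1,\ldots,d_5)$.
\begin{itemize}
\item[(i)] If $d_5/d_4$ is even, the integral Hodge conjecture for one-cycles
holds on $A$.
\item[(ii)] If $d_5/d_3$ is odd, it fails, and the algebraic classes in
$H_2(A,\Z)$ are exactly the even multiples of $\gamma_L$.
\end{itemize}
In particular for the type $(1,1,1,1,d)$ it holds if and only if $d$ is even.
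\end{thm}
\begin{proof}
The Hodge classes in $H_2(A,\Z)$ are the multiples of $\gamma_L$. In case (i) one
has $m(\gamma_L)=1$ by \eqref{dualtype}, and Theorem~\ref{all} applies. In case
(ii) the odd multiples are excluded by Corollary~\ref{even}, while $2\gamma_L$ is
effective by Lemma~\ref{prym} and Lemma~\ref{isogeny}.
\end{proof}

\noindent
On a very general principally polarized abelian variety $(B,\Theta)$ of dimension
$g=4$ or $5$ the algebraic classes of codimension $c$, $2\leq c\leq g-1$, are
exactly the even multiples of $\Theta^c/c!$
\cite[Theorem~1.1 and Corollary~1.2]{EGS1}. Combining this with
Theorem~\ref{main} we obtain the whole image of the cycle class mapping for the
types $(1,1,1,1,d)$.

\begin{cor}\label{image}
Let $(A,L)$ be very general of type $(1,1,1,1,d)$. The algebraic classes have
index 2 in the group of integral Hodge classes of codimension $c$ if $c=2,3$, or
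if $c=4$ and $d$ is odd. In all other cases the index is 1.
\end{cor}
\begin{proof}
Only $c=2,3$ remain to be considered. The Hodge classes are then the multiples of
$L^c/c!$. The polarization $L$ is the pull-back of a principal one by an isogeny,
so $2L^c/c!$ is algebraic. Suppose $L^c/c!$ were algebraic. By
(\ref{families})(a) it would be algebraic on $B\times E$, where $(B,\Theta)$ is a
very general principally polarized fourfold and $E$ is an elliptic curve with a
polarization of degree $d$. Its restriction to $B\times\{0\}$ is $\Theta^c/c!$,
which is not algebraic.
\end{proof}

\noindent
For $d=2$ the subtraction $3\gamma_L-2\gamma_L$ cannot be avoided.

\begin{thm}\label{effective}
Let $(A,L)$ be very general of type $(1,1,1,1,2)$ and let $k$ be a positive
integer. Then $k\gamma_L$ is effective if and only if $k\geq2$.
\end{thm}
\begin{proof}
By Theorem~\ref{all} we only have to exclude $k=1$. If $\gamma_L$ is effective,
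it is the class of an irreducible curve. Let $f:C\to A$ be its normalization.
Then $f^*$ embeds $H=H^1(A,\Z)$, with the form $\gamma_L$ of type $(1,2,2,2,2)$,
isometrically in $H^1(C,\Z)$. Let $M$ be the saturation of $H$, and let $P$ be
the orthogonal projection of $H^1(C,\Q)$ onto $M_\Q$. One has
\[
2P\bigl(H^1(C,\Z)\bigr)\subset2H^\vee\subset H .
\]
So $\sigma=1-2P$ is an automorphism of the polarized Hodge structure
$H^1(C,\Z)$, with $\sigma^2=1$. By Torelli's theorem there is an automorphism
$\iota$ of $C$ with $\iota^*=\pm\sigma$. Since $g(C)\geq5$, one has $\iota^2=1$.

If $\iota^*=-\sigma$, then $A$ is isogenous to the Jacobian of $C/\iota$. Curves
of genus five have 12 moduli.

If $\iota^*=\sigma$, then $M$ is the anti-invariant lattice of the double
covering $C\to C/\iota$, and $A$ is isogenous to its Prym variety. Let $h$ be the
genus of $C/\iota$ and let $2r$ be the number of branch points, so that
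$h+r=6$. For $r\leq1$ the intersection form on $M$ is divisible by 2 \cite{Mu}.
This is impossible because $\gamma_L$ takes an odd value. So $r\geq2$, and the
covering has $3h-3+2r=15-r\leq13$ moduli.

In both cases $A$ lies in a countable union of subvarieties of dimension at most
13 of the 15-dimensional moduli space, so it is not very general.
\end{proof}

\begin{que}\label{open}
Is $\gamma_L$ algebraic on a very general fivefold of type $(1,1,1,2,2)$? An
affirmative answer would extend, by the isogenies of Lemma~\ref{isogeny}, to all
the types not covered by Theorem~\ref{main}. Our construction does not reach this
case. A covering with $\dim A_X=5$ and two local monodromies conjugate to
$\varepsilon$ has at most 16 branch points, and so at most 13 moduli.
\end{que}

\appendix
\section{An isoperimetric inequality on the torus}

The following is a form of the Poincar\'e inequality for functions of bounded
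variation. We include the short proof.

\begin{lem}\label{isoperimetric}
Let $C$ be a closed oriented surface and let $h:C\to T^3$ be a smooth mapping
with $h_*[C]=0$ in $H_2(T^3,\Z)$. Then
\[
\dist(\vol(h_*C),0)\leq K:=\sum_{i<j}\int_C|h^*(dx_i\wedge dx_j)| .
\]
\end{lem}
\begin{proof}
Let $h_*C=\partial B$. By the change of variables formula the current $B$ is given
by an integer valued function $\chi\in L^1(T^3)$, which counts the preimages of a
point with signs. The mean value $\overline\chi$ represents $\vol(h_*C)$. For a
smooth function $\varphi$ Stokes' formula gives
\[
\int_{T^3}\chi\,\frac{\partial\varphi}{\partial x_1}
=\int_Bd(\varphi\,dx_2\wedge dx_3)=\int_Ch^*(\varphi\,dx_2\wedge dx_3),
\]
and similarly for $x_2$ and $x_3$. So the three distributional derivatives of
$\chi$ are measures, and the sum of their total variations is at most $K$. It
follows that $\|\chi(\cdot+t)-\chi\|_{L^1}\leq K$ for every $t\in[0,1]^3$. For a
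smooth function this is seen by integrating the derivatives along the coordinate
directions, and the general case follows by convolution with a mollifier.
Averaging over $t$ we obtain $\|\chi-\overline\chi\|_{L^1}\leq K$. Since $\chi$ is
integer valued, $|\chi-\overline\chi|\geq\dist(\overline\chi,\Z)$ almost
everywhere.
\end{proof}

\end{document}
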